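\documentclass[12pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Birational Calabi--Yau Manifolds Not Related by Deformations and Ordinary Flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C.-L. Wang conjectured that every $K$-equivalence of smooth projective varieties breaks into ordinary flops after suitable deformations. We show that this fails in every complex dimension $n\ge24$. The obstruction is a mod $2$ variant of the Milnor genus, which is a homotopy invariant and is preserved by ordinary flops of spin manifolds. It takes different values on the two small resolutions of an explicit determinantal Calabi--Yau variety. We also prove that ordinary flops generate the kernel of the complex elliptic genus over the integers, which extends a theorem of Totaro. Hence no cobordism invariant that is preserved by all ordinary flops can detect the counterexamples.
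\end{abstract}

\maketitle

\section{Introduction}

In the 1990s, Batyrev proved that birational Calabi--Yau manifolds have equal Betti numbers \cite{Bat}, and Kontsevich extended this to Hodge numbers. The natural setting for such results is $K$-equivalence. Two smooth complex projective varieties are \emph{$K$-equivalent} if their canonical divisors have the same pull-back to a common resolution. The basic example is the \emph{ordinary $\PP^r$-flop} \cite{LLW}. Here $F$ and $F'$ are vector bundles of rank $r+1$ on a smooth projective base, and a subvariety $\PP(F)$ with normal bundle $F'\otimes\OO(-1)$ is replaced by $\PP(F')$ with normal bundle $F\otimes\OO(-1)$.

There are many other $K$-equivalences, but the best understood ones simplify under deformation. Birational smooth minimal threefolds are connected by flops \cite{Kol}, and these split into ordinary flops after a perturbation of the almost complex structure (see \cite{LR}). Birational projective hyperk\"ahler manifolds are deformation equivalent \cite{Huy}.

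Evidence in all dimensions came from cobordism. In 2000, Totaro showed that ordinary $\PP^1$-flops generate the kernel of the complex elliptic genus on $\Omega^U_*\otimes\Q$, and he proved the analogous statement for $\Omega^{SU}_*[1/2]$ \cite{Tot}. Wang \cite{Wang2} and Borisov and Libgober \cite{BL} then proved that this genus is invariant under $K$-equivalence. Every $K$-equivalence is therefore a combination of ordinary flops in rational cobordism. In his \emph{soft decomposition} conjecture \cite{Wang1}, Wang proposed that the birational map itself decomposes into such flops once the two varieties are deformed symplectically. We state only the following consequence, which forgets the map.

\begin{conjecture}[Wang]\label{con}
Any two $K$-equivalent smooth projective varieties are connected by finitely many ordinary flops and deformations of the complex or symplectic structure.
\end{conjecture}

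The conjecture offers a route to general invariance theorems. For example, quantum cohomology is known to be invariant, up to analytic continuation, under all ordinary flops \cite{LLW,LLQW}. To our knowledge, no counterexample has been given before.

We disprove the conjecture by adapting the method that Wilfong used to construct toric generators of $\Omega^U_*$ \cite{Wil} (see also \cite{SU}). That method has two steps. A local birational modification shifts the Milnor genus by a universal amount, so only a residue class matters. The required residue is then found on a twisted tower of projective bundles, where it is a binomial expression governed by Lucas's theorem. We find a residue that ordinary flops cannot change, and we use towers of Grassmann bundles to change it.

An ordinary flop makes sense as a surgery on smooth manifolds (Definition \ref{flop}). Call two closed smooth manifolds \emph{softly equivalent} if they are joined by a finite chain of closed smooth manifolds in which every step is an ordinary flop or a homotopy equivalence. This allows all deformations of complex, almost complex, or symplectic structures. By a \emph{Calabi--Yau manifold} we mean a simply connected smooth projective variety $X$ with trivial canonical bundle and with $H^i(X,\OO_X)=0$ for $0<i<\dim X$.

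\begin{thm}\label{main}
If the positive integer $k$ is not a power of two, then there are two birational Calabi--Yau manifolds of complex dimension $8k$ that are not softly equivalent.
\end{thm}

\begin{thm}\label{all}
For every $n\ge24$, there are two birational smooth projective $n$-folds with trivial canonical bundles that are not softly equivalent. Thus Conjecture \ref{con} is false in all of these dimensions.
\end{thm}

One might suspect that the obstruction is torsion in the quotient of $\Omega^U_*$ by flops, which Totaro's rational theorem would miss. A second application of Wilfong's method shows that there is no such torsion.

\begin{thm}\label{integral}
The kernel of the complex elliptic genus on $\Omega^U_*$ is generated as an abelian group by the differences of smooth projective varieties related by an ordinary $\PP^1$-flop. In particular, the difference of two $K$-equivalent varieties is an integral combination of such differences.
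\end{thm}

The obstruction is instead a characteristic number which is invariant only under flops of \emph{spin} manifolds. This suffices because a chain of flops that starts at a spin manifold consists of spin manifolds.

\begin{defn}
Let $M$ be a closed smooth manifold of real dimension $16k$. Factor the following sum of its Stiefel--Whitney classes formally:
\[
1+w_8+w_{16}+\dots+w_{8k}=\prod_{i=1}^k(1+t_i).
\]
Put $\nu=\sum t_i^k\in H^{8k}(M;\Z/2)$. The \emph{squared Milnor genus} of $M$ is
\[
\mu[M]=\langle\nu^2,[M]\rangle\in\Z/2.
\]
\end{defn}

Since $\mu$ is a Stiefel--Whitney number, it is invariant under homotopy equivalence and unoriented cobordism. On a complex manifold, $w_{8i}$ is the reduction of $c_{4i}$.

Section 2 proves the invariance of $\mu$ and constructs the varieties $X(a,b)$ and $X'(a,b)$. Section 3 evaluates $\mu$ on them and proves Theorem \ref{main}. Section 4 proves Theorem \ref{all} and extends both results to flops of projective bundles that do not come from vector bundles. Section 5, which is independent of the counterexamples, proves Theorem \ref{integral}. Section 6 lists what remains open.

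\section{Ordinary Flops and Determinantal Varieties}

In Sections 2 to 4, singular cohomology has coefficients in $\Z/2$ unless others are specified. A manifold is called spin if $w_1=w_2=0$. Projective and Grassmann bundles parametrize subspaces.

\begin{defn}\label{flop}
Let $F$ and $F'$ be Hermitian vector bundles of rank $r+1\ge2$ on a closed smooth manifold $S$. The circle acts on the unit sphere bundle of $F\oplus F'$ by $\lambda(v,v')=(\lambda v,\lambda^{-1}v')$, with quotient
\[
M=M(F,F')=\PP(F\oplus\overline{F'}).
\]
Split $M$ into $M_+=\{|v'|\le|v|\}$ and $M_-=\{|v|\le|v'|\}$. Suppose that a closed manifold $X$ contains $M_+$ as a submanifold of codimension zero, so that $X=X_0\cup_\partial M_+$. Then $X'=X_0\cup_\partial M_-$ is an \emph{ordinary flop} of $X$.
\end{defn}

The piece $M_+$ is the disc bundle of $F'\otimes\OO(-1)$ over $\PP(F)$, and $M_-$ is the disc bundle of $F\otimes\OO(-1)$ over $\PP(F')$. An algebraic ordinary flop has this form up to homeomorphism, which is all that we need. Indeed, the two varieties have a common blow-up, with exceptional divisor $\PP(F)\times_S\PP(F')$ and normal bundle $\OO(-1,-1)$. The two contractions send a tubular neighborhood of this divisor onto $M_+$ and $M_-$.

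\begin{prop}\label{invariance}
Let $X'$ be an ordinary flop of a closed spin manifold $X$. Then $X'$ is spin. If the real dimension is $16k$, then $\mu[X']=\mu[X]$.
\end{prop}

\begin{proof}
Up to homotopy, each of the inclusions $X_0\subset X$, $X_0\subset X'$, and $M_+\subset M$ is the inclusion of the complement of a closed submanifold of codimension $2r+2\ge4$. Each therefore induces isomorphisms on $H^1$ and $H^2$. Since $X_0$ and $M_+$ lie in $X$, they are spin. It follows that $X'$ and $M$ are spin.

The manifolds $X_0$, $M_+$, and $M_-$ have a common boundary, and $X$, $X'$, and $M$ are their pairwise unions. Hence $[X]+[X']=[M]$ in unoriented cobordism. It is now enough to show that $\langle\nu^2,[M]\rangle=0$ for every class $\nu\in H^{8k}(M)$.

Let $h$ be the reduction of $c_1(\OO(1))$ on the projective bundle $M$, so that $\Sq^1h=0$ and $\Sq^2h=h^2$. By the Leray--Hirsch theorem, $\nu=\sum\gamma_ih^i$ with $\gamma_i\in H^*(S)$. Thus $\nu^2=\sum\gamma_i^2h^{2i}$. The term $\gamma_0^2$ is zero because $\dim S<16k$. For $i\ge1$, the Cartan formula gives
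\[
\gamma_i^2h^{2i}=\Sq^2\left(\gamma_i^2h^{2i-1}\right)+\Sq^1\left(\gamma_i\,(\Sq^1\gamma_i)\,h^{2i-1}\right).
\]
By Wu's formula, the operations $\Sq^1$ and $\Sq^2$ into the top cohomology of a closed spin manifold vanish. So every term is zero.
\end{proof}

To change $\mu$, we replace the lines in an ordinary flop by planes. The resulting birational maps are Grassmannian flops (see \cite{DS}, and see \cite{JKLMR} for determinantal Calabi--Yau varieties). The point of the next definition is the choice of base and bundle.

\begin{defn}
Fix integers $a,b\ge2$, and let
\[
P=\Gr(2,2a+2)\times\Gr(2,2b+2).
\]
Let $U_1$ and $U_2$ be the duals of the tautological rank two bundles of the factors. Set
\[
L=(\det U_1)^{\otimes a}\otimes(\det U_2)^{\otimes b},\qquad V=U_1\oplus U_2\oplus L.
\]
For a general homomorphism $\phi\colon\OO_P^{\oplus5}\to V$, define
\begin{align*}
X(a,b)&=\{(p,\Lambda)\mid\Lambda\subset\ker\phi_p\}\subset P\times\Gr(2,5),\\
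X'(a,b)&=\{(p,\Lambda)\mid\Lambda\subset\ker\phi_p^*\}\subset\Gr(2,V^*).
\end{align*}
In either case, $U_0$ denotes the rank two bundle with fiber $\Lambda^*$.
\end{defn}

\begin{prop}\label{CY}
The varieties $X=X(a,b)$ and $X'=X'(a,b)$ are birational Calabi--Yau manifolds of complex dimension $n=4(a+b-1)$.
\end{prop}

\begin{proof}
They are the zero loci of the sections of $U_0\otimes V$ and $U_0^{\oplus5}$ induced by $\phi$. Since $V$ is globally generated, Bertini's theorem shows that both sections are transverse to zero for general $\phi$. So $X$ and $X'$ are smooth of pure dimension $4(a+b)+6-10=n$. By adjunction, the canonical bundle of each is the pull-back of $K_P\otimes(\det V)^{\otimes2}$, which is trivial.

For the same reason, the locus in $P$ where $\phi$ has corank exactly $c$ is empty or smooth of codimension $c^2$. Both varieties map isomorphically onto this locus for $c=2$. For $c\ge3$ their fibers over it are $\Gr(2,c)$, so its preimages have codimension
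\[
c^2-4-2(c-2)=c(c-2)\ge3.
\]
Thus $X$ and $X'$ have isomorphic dense open subsets. The remaining properties are birational invariants, and we check them for $X$.

The first two components of $\phi$ are injective linear maps $\C^5\to H^0(U_i)$. Hence the zero locus $T\subset P\times\Gr(2,5)$ of the section of $U_0\otimes(U_1\oplus U_2)$ is a tower of two Grassmann bundles over $\Gr(2,5)$, with fiber
\[
R=\Gr(2,2a)\times\Gr(2,2b).
\]
The variety $X$ is cut out of $T$ by a section of $U_0\otimes L$. Adjunction gives $K_T=\det(U_0\otimes L)^{-1}$, so the Koszul resolution is
\[
0\to K_T\to U_0^*\otimes L^{-1}\to\OO_T\to\OO_X\to0.
\]
On $R$, the bundle $L$ is very ample and $K_R=L^{-2}$. By Kodaira vanishing and Serre duality, $L^{-1}$ has no cohomology on $R$. Therefore $U_0^*\otimes L^{-1}$ has no cohomology on $T$. Since $T$ is rational of dimension $n+2$, we obtain $H^0(\OO_X)=\C$ and $H^i(\OO_X)=0$ for $0<i<n$.

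Finally, every fiber of $X\to\Gr(2,5)$ is the intersection of $R$, embedded by $L$, with a linear subspace of codimension at most two. The Lefschetz theorem for arbitrary linear sections \cite[Part II, Chapter 1]{GM} says that the inclusion of such a section induces isomorphisms on $\pi_i$ for $i<\dim R-2$. As $\dim R\ge8$, all fibers are connected and simply connected. Every covering space of $X$ thus descends to $\Gr(2,5)$ and is trivial.
\end{proof}

\section{Counterexamples in Some Dimensions Divisible by Eight}

The cohomology rings of these Grassmann bundles are complicated. Modulo the image of $\Sq^2$, however, the computation of $\mu$ becomes a Milnor genus computation on a tower of projective bundles. This device is the complex analogue of the use of $\Sq^1$ to isolate Pontryagin numbers in oriented cobordism \cite{Wall}.

Let $A$ be a closed manifold with no cohomology in odd degrees. Then $D=\Sq^2$ is a derivation of $H^*(A)$ with $D^2=0$. Its kernel is a ring containing all squares, and its image is an ideal in that ring. For $x,x'\in\ker D$, write $x\sim x'$ if $x+x'$ is in the image of $D$. If $A$ is spin, then equivalent classes have the same value on $[A]$.

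For a complex bundle $E$ of rank two, put $u(E)=c_2(E)^2\in H^8(A)$. Dualizing a bundle does not change its Chern classes mod $2$.

\begin{lem}\label{rules}
Let $E$ and $F$ be complex bundles of rank two on $A$, and let $N$ be a complex line bundle. Then
\begin{align*}
c(E\otimes N)^2&\sim1+u(E), & c_2(E)\,c_2(E\otimes N)&\sim u(E),\\
c(E\otimes F)^2&\sim\bigl(1+u(E)+u(F)\bigr)^2, & c_4(E\otimes F)&\sim u(E)+u(F).
\end{align*}
\end{lem}

\begin{proof}
If $x=\sum l_i\alpha_i$ with $l_i\in H^2(A)$, then $x^2=D(\sum l_i\alpha_i^2)\sim0$. So the ideal generated by $H^2(A)$ can be ignored inside a square.

Write $e_i=c_i(E)$, $f_i=c_i(F)$, and $l=c_1(N)$. The splitting principle gives $De_2=e_1e_2$ and $Df_2=f_1f_2$, together with
\begin{align*}
c(E\otimes N)&=1+e_1+(e_2+e_1l+l^2),\\
c(E\otimes F)&=1+(e_1^2+e_1f_1+f_1^2)+e_1f_1(e_1+f_1)+c_4(E\otimes F),\\
c_4(E\otimes F)&=e_2^2+f_2^2+(e_1+f_1)(f_1e_2+e_1f_2).
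\end{align*}
The two formulas for squares follow. The other two follow from
\[
e_2(e_1l+l^2)=D(e_2l),\qquad(e_1+f_1)(f_1e_2+e_1f_2)=D(f_1e_2+e_1f_2).\qedhere
\]
\end{proof}

\begin{prop}\label{value}
Suppose that $a,b\ge2$ and $a+b=2k+1$. Then
\[
\mu[X(a,b)]=0\qquad\text{and}\qquad\mu[X'(a,b)]=\binom{2k+1}{a}\bmod2.
\]
\end{prop}

\begin{proof}
In order to have spin ambient spaces, we regard $X=X(a,b)$ and $X'=X'(a,b)$ as subvarieties of
\[
A=P\times\Gr(2,6)\qquad\text{and}\qquad A'=\Gr(2,V^*\oplus\OO).
\]
In each case, the former ambient space is the zero locus of a transverse section of $U_0$. In $K$-theory,
\begin{align*}
TP&=(2a+2)U_1+(2b+2)U_2-U_1\otimes U_1^*-U_2\otimes U_2^*,\\
TA&=TP+6U_0-U_0\otimes U_0^*,\\
TA'&=TP+U_0\otimes(V^*\oplus\OO)-U_0\otimes U_0^*.
\end{align*}
These have even first Chern class, so $A$ and $A'$ are spin. They have no cohomology in odd degrees. As topological bundles, the normal bundles of $X$ and $X'$ are the restrictions of $U_0\otimes(V\oplus\OO)$ and $U_0^{\oplus6}$. The top Chern classes of these bundles are Poincar\'e dual to $X$ and $X'$.

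Put $y=u(U_0)$, $u=u(U_1)$, and $v=u(U_2)$. By Lemma \ref{rules}, the two dual classes are equivalent to
\begin{equation}\label{dual}
y(y+u)(y+v)\qquad\text{and}\qquad y^3.
\end{equation}
The tangent bundles of $X$ and $X'$ are restrictions of virtual bundles on $A$ and $A'$. By the same lemma, the total Chern classes $c$ of these virtual bundles satisfy
\[
c^2\sim(1+u^2)^{a+1}(1+v^2)^{b+1}\left(\frac{(1+y^2)^2}{\bigl(1+(y+u)^2\bigr)\bigl(1+(y+v)^2\bigr)}\right)^{\pm1},
\]
with the plus sign for $X$ and the minus sign for $X'$.

The component of $c^2$ of degree $16i$ is $c_{4i}^2$, and $\nu^2$ is the $k$th Newton polynomial in these components. So in both cases
\[
\nu^2\sim(a+1)u^{2k}+(b+1)v^{2k}+(y+u)^{2k}+(y+v)^{2k}.
\]
On $\Gr(2,2m+2)$, the $2m$th power of the second Chern class of the dual tautological bundle is the class of a point. Thus $u^{a+1}=v^{b+1}=0$ and $\langle u^av^b,[P]\rangle=1$, and $y^2$ has degree one on the fibers over $P$. Since $a,b\ge2$, we have $2k>\max(a,b)$. Therefore
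\begin{equation}\label{nu}
\nu^2\sim(y+u)^{2k}+(y+v)^{2k}.
\end{equation}

By \eqref{dual} and \eqref{nu}, the number $\mu[X]$ is the coefficient of $y^2u^av^b$ in
\[
y(y+u)^{2k+1}(y+v)+y(y+u)(y+v)^{2k+1}.
\]
The first summand has degree one in $v$, and the second has degree one in $u$. Hence $\mu[X]=0$.

On $A'$, the inclusion of the tautological subbundle is a nowhere vanishing section of $U_0\otimes(V^*\oplus\OO)$. The top Chern class of this bundle is therefore zero, and Lemma \ref{rules} yields
\[
y(y+u)(y+v)\sim0.
\]
So $y$ can be replaced by $v$ in any polynomial in $y,u,v$ that multiplies $y(y+u)$. Likewise, it can be replaced by $u$ in any such polynomial that multiplies $y(y+v)$. This gives
\[
y^3\nu^2\sim\bigl(y(y+u)v^2+y(y+v)u^2\bigr)(u+v)^{2k-1}.
\]
Integration along the fibers of $A'\to P$ sends $y^2$ to $1$ and $y$ to $0$. Consequently,
\[
\mu[X']=\left\langle(u^2+v^2)(u+v)^{2k-1},[P]\right\rangle=\left\langle(u+v)^{2k+1},[P]\right\rangle=\binom{2k+1}{a}.\qedhere
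\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a$ be the largest power of two dividing $2k$, and let $b=2k+1-a$. Since $k$ is not a power of two, $2\le a\le2k/3$, and so $b\ge2$. The only nonzero binary digit of $a$ also occurs in $2k+1$. By Lucas's theorem, $\binom{2k+1}{a}$ is odd.

By Propositions \ref{CY} and \ref{value}, the varieties $X(a,b)$ and $X'(a,b)$ are birational Calabi--Yau manifolds of dimension $8k$ on which $\mu$ takes the values $0$ and $1$. Both are spin. Homotopy equivalences preserve the spin condition and $\mu$. By Proposition \ref{invariance}, so do ordinary flops of spin manifolds. Hence the two varieties are not softly equivalent.
\end{proof}

\begin{example}\label{ex}
The first case is $k=3$, with $a=2$ and $b=5$. Here $P=\Gr(2,6)\times\Gr(2,12)$, and the locus where $\phi$ has rank at most three has dimension $24$. In this dimension,
\[
\mu=c_4^6+c_4^2c_8^2+c_{12}^2\bmod2.
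\]
This Chern number is even on the small resolution $X(2,5)$. It is odd on the small resolution $X'(2,5)$, because $\binom72=21$.
\end{example}

\begin{rem}
Proposition \ref{value} does not depend on the line bundle $L$. If $L$ is replaced by $L\otimes H$ with $H$ ample on $P$, then both canonical bundles become the pull-back of $H^{\otimes2}$, which is nef and big. The Lefschetz argument still shows that the varieties are connected. So the conjecture also fails for smooth minimal models of general type.
\end{rem}

\section{Counterexamples in the Remaining Large Dimensions}

The other dimensions are reached by multiplying by an abelian variety and evaluating $\mu$ on a fiber of the resulting map to a torus.

\begin{proof}[Proof of Theorem \ref{all}]
Put $g=n-24$. Consider closed connected spin manifolds $Y$ of real dimension $2n$ with $H^1(Y;\Z)\cong\Z^{2g}$. Choose a smooth map $f\colon Y\to(S^1)^{2g}$ that induces an isomorphism on $H^1(-;\Z)$. Let $\mu_g[Y]$ be the value of $\mu$ on a regular fiber of $f$. This fiber has real dimension $48$ and trivial normal bundle. It is therefore spin, and
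\[
\mu_g[Y]=\left\langle(w_8^3+w_8w_{16}+w_{24})^2\,\theta,[Y]\right\rangle,
\]
where $\theta$ is the reduction of the product of a basis of $H^1(Y;\Z)$. This shows that $\mu_g$ is well defined and homotopy invariant.

Let $Y'=Y_0\cup M_-$ be an ordinary flop of $Y=Y_0\cup M_+$. As in Proposition \ref{invariance}, $Y'$ is spin, and restriction to $Y_0$ identifies $H^1(Y;\Z)$ with $H^1(Y';\Z)$. The fibers of $M_+\to S$ are simply connected. After a homotopy, we may thus assume that near $M_+$ the map $f$ factors through a smooth map $f_S\colon S\to(S^1)^{2g}$.

The maps $f|_{Y_0}$ and $f_S$ define a map $f'$ on $Y'$ which again induces an isomorphism on $H^1(-;\Z)$. Over a common regular value $t$, the fibers of $f$ and $f'$ differ by an ordinary flop with base $f_S^{-1}(t)$. Proposition \ref{invariance} gives $\mu_g[Y']=\mu_g[Y]$.

Now let $B$ be an abelian variety of dimension $g$. The varieties $X(2,5)\times B$ and $X'(2,5)\times B$ are birational and have trivial canonical bundles, so they are $K$-equivalent. By Example \ref{ex}, $\mu_g$ takes the values $0$ and $1$ on them.
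\end{proof}

Definition \ref{flop} follows \cite{Tot,LLW} in using vector bundles. One could more generally build $M=M_+\cup M_-$ from any principal bundle over $S$ with group
\[
G=\bigl(U(r+1)\times U(r+1)\bigr)/\{(\lambda,\lambda^{-1})\mid\lambda\in S^1\}.
\]
Call the resulting surgery a \emph{twisted ordinary flop}. The class $h$ used in Proposition \ref{invariance} need not exist in this case, but the conclusion survives.

\begin{prop}\label{twisted}
Theorems \ref{main} and \ref{all} remain true if twisted ordinary flops are allowed in the definition of soft equivalence.
\end{prop}

\begin{proof}
The only step that needs a new argument is the vanishing of $\mu[M]$. Here $M$ is a spin manifold of dimension $16k$, and $M\to S$ is a $G$-bundle with fiber $\Phi=\C P^{2r+1}$. Both $\Phi$ and $S$ have real dimension congruent to $2$ mod $4$.

A central extension $\widetilde G$ of $G$ by $\pm1$ acts on the spin structure of $\Phi$. The obstruction to lifting our bundle to $\widetilde G$ pulls back to $w_2$ of the vertical tangent bundle. Since $M$ is spin and $H^i(S)\to H^i(M)$ is injective for $i\le2$, the base $S$ is orientable and this obstruction is $w_2(S)$. So the Dirac operator of $S$ is globally defined after twisting by any representation of $\widetilde G$ in which $-1$ acts as $-1$.

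Every $KO$-characteristic class of $M$ is an integral combination of bundles $\xi_1\otimes\xi_2$, where $\xi_1$ is a real bundle on $S$ and $\xi_2$ comes from a real $G$-bundle on $\Phi$. In dimensions congruent to $2$ mod $4$, conjugation interchanges the two half-spin bundles. The equivariant index of the Dirac operator of $\Phi$ twisted by $\xi_2$ is therefore $\sigma-\bar\sigma$, where the representation $\sigma$ is the kernel. By the index theorem for families \cite{AS},
\begin{align*}
\left\langle\hat A(M)\ch\bigl((\xi_1\otimes\xi_2)_\C\bigr),[M]\right\rangle
&=\left\langle\hat A(S)\ch\bigl((\xi_1)_\C\bigr)(\ch\sigma-\ch\bar\sigma),[S]\right\rangle\\
&=2\left\langle\hat A(S)\ch\bigl((\xi_1)_\C\bigr)\ch\sigma,[S]\right\rangle.
\end{align*}
The second equality holds because only components of $\ch\sigma$ of degree congruent to $2$ mod $4$ contribute. The last bracket is the index of a twisted Dirac operator on $S$, so it is an integer. Thus all $KO$-characteristic numbers of $M$ are even.

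Let $\eta$ be the class of the circle with its nonbounding spin structure. All $KO$-characteristic numbers and all Stiefel--Whitney numbers of $\eta\cdot[M]$ now vanish. These numbers determine a spin cobordism class \cite{ABP}, so $\eta\cdot[M]=0$. The stable map $S^{16k}\to M\mathrm{Spin}$ representing $M$ therefore extends over $C=S^{16k}\cup_\eta e^{16k+2}$.

If $\Theta$ is the Thom class, then
\[
\Sq^2(\nu^2\Theta)=\Sq^1\bigl(\nu(\Sq^1\nu)\Theta\bigr).
\]
The right side pulls back to zero on $C$, since $H^{16k+1}(C)=0$. But $\Sq^2$ is injective on $H^{16k}(C)$. So $\nu^2\Theta$ pulls back to zero, which means that $\mu[M]=0$.
\end{proof}

\section{Flops in Integral Complex Cobordism}

Write $\Omega_n$ for the complex cobordism group in complex dimension $n$. Let $s_n$ be the usual Milnor genus, obtained by evaluating the sum of the $n$th powers of the Chern roots. Put $m_n=p$ if $n+1$ is a power of the prime $p$, and $m_n=1$ otherwise.

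For rank two bundles $F$ and $F'$ on a stably complex manifold $S$, give $M(F,F')$ the stably complex structure
\begin{equation}\label{structure}
TS\oplus\bigl(F\otimes\OO(1)\bigr)\oplus\bigl(F'\otimes\OO(-1)\bigr).
\end{equation}
Up to sign, its class is the change in cobordism class under an ordinary flop with these data \cite{Tot}. Let $I\subset\Omega_*$ be the subgroup generated by these classes. It is an ideal.

The cobordism group of triples $(S,F,F')$ is generated by smooth projective varieties with algebraic bundles. Each algebraic triple occurs in a flop of the projective variety $\PP_{\PP(F)}\bigl((F'\otimes\OO(-1))\oplus\OO\bigr)$. So $I$ is the group generated by the differences in Theorem \ref{integral}. Totaro proved that $I\otimes\Q$ is the kernel of the elliptic genus on $\Omega_*\otimes\Q$, and that the quotient is a polynomial ring on generators of degrees $1,2,3,4$. It remains to show that $\Omega_*/I$ has no torsion.

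\begin{lem}\label{gcd}
For each $n\ge5$, some element of $I_n$ has Milnor genus $m_nm_{n-1}$.
\end{lem}

\begin{proof}
We use the towers considered in \cite{Tot}. Let $S=\prod_{i=1}^4\C P^{d_i}$ with $\sum d_i=n-3$, and let $L_i$ be the hyperplane bundles, with first Chern classes $x_i$. Take $F=L_1\oplus L_2$ and $F'=L_3^*\oplus L_4^*$. The class $h=c_1(\OO(1))$ satisfies $\prod(h+x_i)=0$. So $h^{3+j}$ integrates along the fibers to $(-1)^j$ times the complete symmetric polynomial of degree $j$ in the $x_i$. Up to a sign depending only on $n$, the Milnor genus of \eqref{structure} is then
\[
f(d_1)+f(d_2)+(-1)^n\bigl(f(d_3)+f(d_4)\bigr),\qquad f(d)=\sum_{j=0}^d g(j),\quad g(j)=(-1)^j\binom nj.
\]
Let $\delta$ be the greatest common divisor of these numbers. We must show that $\delta$ divides $m_nm_{n-1}$.

Comparing $(d_1,d_2)=(j,0)$ with $(j-1,1)$ gives $g(j)\equiv g(1)\bmod\delta$ for $1\le j\le n-3$. If $n$ is odd, comparing $(d_1,d_3)=(1,0)$ with $(0,1)$ also gives $2g(1)\equiv0\bmod\delta$. Since $g(n-j)=(-1)^ng(j)$ and $n\ge5$, it follows that
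\begin{equation}\label{congruence}
(-1)^j\binom nj\equiv-n\bmod\delta\qquad(1\le j\le n-1).
\end{equation}
Subtracting consecutive congruences gives
\begin{equation}\label{congruence2}
\binom{n+1}{j}\equiv0\bmod\delta\qquad(2\le j\le n-1).
\end{equation}

Let $p$ be a prime dividing $\delta$. Then $p$ divides $\binom{n+1}{2}$, so it divides one number $q\in\{n,n+1\}$. By \eqref{congruence} or \eqref{congruence2}, it divides $\binom qj$ for all $0<j<q$. Lucas's theorem implies that $q=p^e$.

Suppose that $p^2$ divides $\delta$. Then $p^2$ divides $\binom{n+1}2$ and hence $q$, and the same congruences show that it divides $\binom{p^e}{p^{e-1}}$. This is impossible, since that coefficient is divisible by $p$ exactly once. So $\delta$ divides $m_nm_{n-1}$.
\end{proof}

The numbers $m_nm_{n-1}$ identify generators in the Conner--Floyd theory of $SU$-cobordism, a fact that L\"u and Panov also combined with toric towers \cite{LP}. We need the following results \cite{CF,Sto}, which are collected in \cite{CLP}.

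Let $\partial\colon\Omega_n\to\Omega_{n-1}$ and $\Delta\colon\Omega_n\to\Omega_{n-2}$ send $[Y]$ to the submanifolds dual to $\det TY$ and to $\det TY\oplus\overline{\det TY}$, respectively.
\begin{enumerate}
\item The map $\Delta$ has a right inverse $\Psi$. The class $\Psi[Y]$ is represented by a $\C P^2$-bundle over $Y$. This bundle and its fiberwise stably complex structure are pulled back from $\C P^\infty$ by the classifying map of $\det TY$.
\item The group $\WW=\ker\Delta$ is a ring under
\[
x*x'=xx'+2\left([\C P^1]^2-[\C P^2]\right)\partial x\,\partial x'.
\]
It is a polynomial ring $\Z[z_1,z_3,z_4,z_5,\dots]$ with $z_n\in\WW_n$, and $s_n[z_n]=\pm m_nm_{n-1}$ for $n\ge3$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{integral}]
The determinant of \eqref{structure} is pulled back from $S$. So $\partial$, $\Delta$, and $\Psi$ act on $M(F,F')$ by changing the base, and all three preserve $I$. In particular, $\WW\cap I$ is an ideal for the product $*$. For the same reason, the Chern number $c_1^j$ vanishes on $I_j$.

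For $n\ge5$, choose $x\in I_n$ as in Lemma \ref{gcd}, and put $z=x-\Psi\Delta x\in\WW\cap I$. By (1) and integration along the fibers, $s_n[\Psi Y]$ is a universal multiple of $c_1^{n-2}[Y]$. Hence
\[
s_n[z]=s_n[x]=m_nm_{n-1}.
\]
Since $s_n$ vanishes on $*$-products of elements of positive degree, $z$ can replace the generator $z_n$. Therefore $\WW/(\WW\cap I)$ is a quotient of $\Z[z_1,z_3,z_4]$.

Now $\Omega_n=\WW_n\oplus\Psi\Omega_{n-2}$ and $\Psi I\subset I$. By induction, $\Omega_n/I_n$ can be generated by $r_n$ elements, where
\[
\sum_n r_nt^n=\frac{1}{(1-t)(1-t^3)(1-t^4)}\cdot\frac1{1-t^2}.
\]
By Totaro's theorem, $r_n$ is also the rank of this group. So the group is free, and $I$ is the whole kernel of the elliptic genus. The last assertion follows because $K$-equivalent varieties have the same elliptic genus \cite{BL,Wang2}.
\end{proof}

\begin{example}
The class $[X'(2,5)]-[X(2,5)]$ is an integral combination of manifolds $M(F,F')$, by Theorem \ref{integral}. The proof of Proposition \ref{invariance} shows that these manifolds cannot all be spin. In particular, they cannot all be $SU$-manifolds. So Totaro's description of the kernel on $\Omega_*^{SU}[1/2]$ fails without inverting $2$, even for differences of birational Calabi--Yau manifolds.
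\end{example}

\section{Conclusion}

Deformations and ordinary flops do not generate $K$-equivalence in any dimension $n\ge24$, although they account for it in integral complex cobordism. The arguments here do not decide Conjecture \ref{con} in dimensions $4$ through $23$. The proof of Proposition \ref{invariance} applies to the square of any Stiefel--Whitney polynomial of middle degree, so other flops may give smaller counterexamples.

Our examples do not contradict the expected invariance of motives, derived categories, or quantum cohomology under $K$-equivalence. They show that these problems cannot be reduced to ordinary flops by deformation alone. It is natural to ask whether the conjecture becomes true when all Grassmannian flops are allowed, and whether the Grassmannians of planes already suffice.

\end{document}
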